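\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\diag}{\operatorname{diag}}
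\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dig}{\operatorname{dig}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title{Orthogonal Grids of Integer Points on the Two-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $d\ge3$ and let $R_D$ be the set of primitive vectors $v\in\Z^d$ with $|v|^2=D$. Only those $D$ for which $R_D$ is non-empty will be considered. As $D\to\infty$ the directions $v/\sqrt D$ equidistribute on the sphere $\mathbb S^{d-1}$. For $d=3$ this is due to Linnik \cite{Linnik} under a congruence condition and to Duke \cite{Duke} in general.

A vector $v\in R_D$ also determines the lattice $\Lambda_v=v^\perp\cap\Z^d$ and its coset $\{w\in\Z^d:w\cdot v=1\}$. We use row vectors. Choose $g_v\in\SL_d(\Z)$ whose first $d-1$ rows span $\Lambda_v$ and whose last row lies in this coset. Choose $k_v\in\SO_d(\R)$ with $vk_v=\sqrt D\,e_d$, and put
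\[
a_\infty=\diag\bigl(D^{-1/(2d-2)},\dots,D^{-1/(2d-2)},D^{1/2}\bigr).
\]
Then $g_vk_va_\infty$ lies in the group $\ASL_{d-1}(\R)$ of matrices $\smat{\theta&0\\y&1}$ with $\det\theta=1$. Its class $[\Delta_v]$ in
\[
\mathcal Z_{d-1}=\ASL_{d-1}(\Z)\backslash\ASL_{d-1}(\R)/\SO_{d-1}(\R)
\]
depends only on $v$ and is called the \emph{orthogonal grid}. Forgetting $y$ gives the \emph{shape} $[\Lambda_v]$ in $\mathcal X_{d-1}=\SL_{d-1}(\Z)\backslash\SL_{d-1}(\R)/\SO_{d-1}(\R)$. All these spaces carry natural probability measures. Aka, Einsiedler and Shapira \cite{AES1,AES2} conjectured that direction and grid equidistribute jointly. For $d\ge4$ the following is known.

\begin{theorem}[\cite{AES2,ERW}]\label{t:old}
Let $d\ge4$. The pairs $(v/\sqrt D,[\Lambda_v])$, $v\in R_D$, equidistribute in $\mathbb S^{d-1}\times\mathcal X_{d-1}$ as $D\to\infty$.
\end{theorem}

The dimensions $d=4,5$ were completed by Einsiedler, R\"uhr and Wirth \cite{ERW}. They removed a congruence condition on $D$ by proving an effective theorem with an error $D^{-\kappa}$. Their method needs the stabilizer of $v$ to be semisimple. For $d=3$ it is a torus, and the following partial results are available.
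\begin{itemize}
\item Suppose that two fixed primes split in $\Q(\sqrt{-D})$. Then the conjecture holds for shapes by \cite{AES1} and for grids by Khayutin \cite{Kh}; see \cite{DWY} for a correction to one step of the latter. Both proofs use the joinings theorem of Einsiedler and Lindenstrauss \cite{EL} and give no rate.
\item Blomer, Brumley and Radziwi\l\l\ \cite{BBR}, improving on \cite{BB}, treat shapes for squarefree $D$, assuming that the $L$-function of $\Q(\sqrt{-D})$ has no zeros close to $1$. Their error term is at best $(\log\log D)^{-1/2}$.
\end{itemize}
We prove the conjecture in dimension three for grids, for arbitrary $D$ and with a rate. Let $\|f\|$ denote the sum of the supremum and the Lipschitz constant of $f$, where $\mathcal Z_2$ is metrized by a left-invariant, right $\SO_2(\R)$-invariant Riemannian metric on $\ASL_2(\R)$.

\begin{theorem}\label{t:main}
Let $d=3$ and $\frac12\le\sigma_0<1$. There is $\kappa=\kappa(\sigma_0)>0$ with the following property. Let $D\ge3$, and suppose that the Dirichlet $L$-function of the quadratic character of $\Q(\sqrt{-D})$ has no zero with $\Re s>\sigma_0$. Then for every bounded Lipschitz function $f$ on $\mathbb S^2\times\mathcal Z_2$,
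\[
\Bigl|\frac1{|R_D|}\sum_{v\in R_D}f\Bigl(\frac v{\sqrt D},[\Delta_v]\Bigr)-\int_{\mathbb S^2\times\mathcal Z_2}f\Bigr|\ll_{\sigma_0}D^{-\kappa/\log\log D}\,\|f\|.
\]
\end{theorem}

The hypothesis is supplied by the recent proof of the quasi-Riemann hypothesis \cite[Theorem 1.1]{QRH}: \emph{no Dirichlet $L$-function has a zero with $\Re s>7/8$.} This gives the following.

\begin{corollary}\label{c:main}
For $d=3$ the estimate of Theorem \ref{t:main} holds for all $D\ge3$ with absolute constants, so the conjecture of Aka, Einsiedler and Shapira on grids is true. In particular, Theorem \ref{t:old} holds for every $d\ge3$.
\end{corollary}

We add three remarks. First, the preprint \cite{QRH} is used only to pass from the theorem to the corollary. To our knowledge Theorem \ref{t:main} was not known even under the generalized Riemann hypothesis. Second, \cite{QRH} and \cite{BBR} together already give the equidistribution of directions and shapes for squarefree $D$. What is new in the corollary is the grids, the remaining $D$, and the rate. Third, our error term is smaller than every power of $1/\log D$, but it is not a power of $D$ as in \cite{ERW}. We have not been able to prove a power saving. The method averages over the divisors of an integer less than $D$, and there are at most $D^{O(1/\log\log D)}$ of them.

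\subsection{Split primes and the two speeds}
A split prime $p$ gives a symmetry $t_p$ of the problem. It moves the direction to one of $p+1$ Hecke neighbours, and it moves the shape to one of $p(p+1)$ neighbours. We call the latter choice the \emph{digit} at $p$.

Suppose that a function of the direction correlates with a function of the shape. By invariance the correlation persists when we average over $D^{c/\log\log D}$ products of very small split primes. Along these products, different neighbours of the shape give almost orthogonal sequences. So each neighbour of the direction is compatible with only a few digits, and the digit is confined to about $p$ values. This contradicts Linnik's basic lemma, by which the digits at different primes are nearly independent and uniform.

The translation part of the grid contributes a further factor $p$, which exactly exhausts this margin. We therefore first treat the grids by themselves. Their neighbours correspond to lines in $\F_p^2$. A fourth moment estimate shows that a large set of correlating lines contains many concurrent ones. Kloosterman sums then place the grid near a torsion section, which is excluded by counting.

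Several ingredients come from earlier work. The combination of the basic lemma with a spectral gap is Linnik's ergodic method, in the form given in \cite{EMV,ELMV}. Testing conditional measures at one prime by averages at another goes back to Host \cite{Host}, and our argument is modelled on the role of the two primes in \cite{EL}. The sieve in Section \ref{s:sieve} is akin to Tao's entropy decrement argument \cite{Tao}. The different speeds of the two factors are exploited in another way in \cite{BBR}. That torsion sections are the obstruction, and that the norm form excludes them, is an idea of \cite{Kh}. Kloosterman sums were used for effective equidistribution on $\ASL_2$ in \cite{Str}.

\section{Translation into Homogeneous Dynamics}

From now on $d=3$, the hypothesis of Theorem \ref{t:main} holds, and $D$ is large in terms of $\sigma_0$. Implied constants may depend on $\sigma_0$. We write $X^\star$ for a power of $X$ with an absolutely bounded exponent, $\E$ for an average, and $e(x)=e^{2\pi ix}$. Put
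\[
\lambda=\log D/\log\log D.
\]
The symbol $\cL$ stands for a quantity $\exp(O(\lambda))$ that may change at each occurrence. Thus the divisor function satisfies $\tau(n)\le\cL$ for $n\le D^\star$. Finally, $\delta>0$ is a small absolute constant, fixed in Section \ref{s:grids}.

\subsection{The primes}
Let $\chi$ be the character of $\Q(\sqrt{-D})$. Call $p$ \emph{split} if $p\nmid2D$ and $\chi(p)=1$, and let $\cP(P)$ be the set of split primes in $(P,2P]$. By the explicit formula, the hypothesis gives $\sum_{p\le x}\chi(p)\log p\ll x^{\sigma_0}\log^2(Dx)$. It also gives $L(1,\chi)\gg1/\log D$; see \cite[Ch.~5]{IK}. By Gauss, $|R_D|$ is comparable to the class number of discriminant $-4D$. With $A_0=3/(1-\sigma_0)\ge6$ we conclude that
\begin{equation}\label{e:input}
|\cP(P)|\ge P^{1/2}\ \text{ for }P\ge(\log D)^{A_0},\qquad \sqrt D/\cL\le|R_D|\le\cL\sqrt D .
\end{equation}
The hypothesis will not be used again.

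Let $c_1=\delta/(3000A_0)$ and $r=\lfloor c_1\lambda\rfloor$. Fix distinct $q_1,\dots,q_r\in\cP((\log D)^{A_0})$ and put
\[
J=2^r,\qquad L_0=(q_1\cdots q_r)^2\le D^{\delta/1000}.
\]
Every quantity $\cL$ is at most $J^{O(1)}$, with an exponent depending on $\sigma_0$. Let $S$ be the set of split primes up to $J$, let $\Q_S=\R\times\prod_{s\in S}\Q_s$, and let $\Z^S=\Z[1/s:s\in S]$.

\subsection{Homogeneous spaces}
Let $\G_0=\SL_2$, $\G_1=\SO_3$, $\G_2=\ASL_2$ and $\G=\G_1\times\G_2$. We write elements of $\G_2$ as $(\theta,y)$. They act on rows by $z\mapsto z\theta+y$. Put
\[
Y_i=\G_i(\Z^S)\backslash\G_i(\Q_S),\qquad K_{i,s}=\G_i(\Z_s),\qquad K_i=\prod_{s\in S}K_{i,s},
\]
and omit the index for $\G$, so that $Y=Y_1\times Y_2$. In each case $Y_i=\G_i(\Z)\backslash(\G_i(\R)\times K_i)$, by strong approximation for $i=0,2$ and because $\Z^3$ has class number one for $i=1$. Integrals without a specified measure refer to Haar probability measure. We use the projections $Y\to Y_2\to Y_0$ and $Y\to Y_1$ without comment.

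For $x\in Y_0$ let $\hgt(x)$ be the least operator norm of $\theta_\infty$ among the representatives $\theta\in\SL_2(\R)\times K_0$ of $x$. The set $\{\hgt>W\}$ has measure $O(W^{-2})$.

For a product $M$ of primes in $S$ let $K_i(M)$ be the principal congruence subgroup. A function has \emph{level} $M$ if it is right $K_i(M)$-invariant. We fix left-invariant Riemannian metrics on the real groups and put
\[
\|\phi\|=\sup|\phi|+\sup_{x,\ b\in\G_i(\R)\setminus\{1\}}\frac{|\phi(xb)-\phi(x)|}{\operatorname{dist}(b,1)}.
\]
Translations at finite places preserve this norm. We say that $\phi$ has \emph{complexity} at most $Z$ if $\|\phi\|\le Z$ and $\phi$ has a level $M\le Z$ prime to $L_0$.

\subsection{The orbit measure}
Fix $v_0\in R_D$. For $p\in S$ the plane $v_0^\perp\subset\Z_p^3$ has an isotropic basis $e_+,e_-$. We scale it so that the matrix $a_p^{-1}$ with rows $e_+,e_-,v_0/D$ lies in $\SL_3(\Z_p)$. The stabilizer of $v_0$ in $\SO_3$ is then the torus of matrices $a_p\diag(z,z^{-1},1)a_p^{-1}$. We embed it in $\G$ as
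\[
\mathsf T=\bigl\{\bigl(a_p\diag(z,z^{-1},1)a_p^{-1},\ \diag(z,z^{-1},1)\bigr)\bigr\},
\]
and let $t_p\in\mathsf T(\Q_p)$ be the element with $z=p$. The images of $t_p$ in the $\G_i$ are also denoted by $t_p$. We have $t_p^{-1}K(p^2)t_p\subset K$, and $K_{i,p}t_pK_{i,p}$ consists of $p(p+1)$, $p+1$ and $p^2(p+1)$ cosets of $K_{i,p}$ for $i=0,1,2$ respectively.

Let $\Omega$ be the set of pairs $(v,k)$ with $v\in R_D$ and $k\in\SO_3(\R)\times K_1$ such that $vk_\infty=\sqrt D\,e_3$ and $vk_s=v_0$ for all $s\in S$. By Witt's theorem such $k$ exist for every $v$. They form a coset of the compact torus $\mathsf T_c=\SO_2(\R)\times\prod_s\mathsf T(\Z_s)$. We give $\Omega$ the probability measure for which $v$ is uniform and $k$ is Haar distributed.

Choose $g_v$ so that its first two rows have a reduced Gram matrix $Q_v$, and so that its last row projects into the parallelogram they span. With $a=(a_\infty,(a_s)_s)$ put
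\[
\tilde x(v,k)=(k,\,g_vka)\in\G(\R)\times K,\qquad g_vka=(\theta,y).
\]
Let $\mu$ be the distribution of the image $x\in Y$ of $\tilde x$. We identify subsets of $Y$ with their preimages in $\Omega$, and write $\mu$ for the measure on $\Omega$ as well.

For $x=\G_2(\Z^S)g\in Y_2$ and $m\in\Z$ let
\[
V_m(x)=\{y\in\Q_S^2:(y,m)\in(\Z^S)^3g\}.
\]
If $x$ comes from $(v,k)$, then $(y,m)=uka$ is a bijection between $V_m(x)$ and the vectors $u\in(\Z^S)^3$ with $u\cdot v=m$. Here $y_s\in\Z_s^2$ if and only if $u\in\Z_s^3$, and
\begin{equation}\label{e:norm}
|u|^2-m^2/D=\sqrt D\,|y_\infty|^2=\epsilon_s\,y_{s,1}y_{s,2}\qquad(s\in S),
\end{equation}
where $\epsilon_s=2e_+\cdot e_-\in\Z_s^\times$. In particular, $Q_v=\sqrt D\,\theta_\infty\theta_\infty^T=\frac{\epsilon_s}2\theta_s\smat{0&1\\1&0}\theta_s^T$.

\begin{lemma}
The measure $\mu$ is invariant under $t_p$ for every $p\in S$.
\end{lemma}

\begin{proof}
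The stabilizer of $v\in R_D$ in $\SO_3(\Z)$ is trivial for $D>3$. So the support of $\mu$ is a union of $\mathsf T_c$-orbits of equal mass, one for each $\SO_3(\Z)$-orbit in $R_D$. Given $(v,k)$, write $kt_p=\gamma k'$ with $\gamma\in\SO_3(\Z[1/p])$ and $k'\in\SO_3(\R)\times K_1$. Then $v'=v\gamma$ is integral and primitive at every prime, so $(v',k')\in\Omega$. Since $g_v\gamma g_{v'}^{-1}\in\ASL_2(\Z[1/p])$, the point $xt_p$ comes from $(v',k')$. As $t_p$ commutes with $\mathsf T_c$, it permutes the orbits and preserves $\mu$.
\end{proof}

Let $\cM$ be the set of the $J$ products $\prod_{i\in I}t_{q_i}$ with $I\subset\{1,\dots,r\}$, and put
\[
\cA\phi(x)=\E_{t\in\cM}\,\phi(xt).
\]
Then $\mu(\cA\phi)=\mu(\phi)$ and $\|\cA\phi\|\le\|\phi\|$. If $\phi$ has level $M$ prime to $L_0$, then $\cA\phi$ has level $ML_0$. The rest of the paper proves the following statement.

\begin{theorem}\label{t:dyn}
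There is an absolute $c>0$ such that $|\mu(f)-\int f|\ll J^{-c}\|f\|$ for every function $f$ of level $1$ on $Y$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
The grid $[\Delta_v]$ depends only on the $\SO_3(\Z)$-orbit of $v$. We may therefore average $f$ over $\SO_3(\Z)$ in its first variable. Then $(k_\infty,g_\infty)\mapsto f(e_3k_\infty^{-1},[g_\infty])$ defines a function of level $1$ on $Y$, and its $\mu$-integral is the average over $R_D$. Now apply Theorem \ref{t:dyn} and note that $J\asymp D^{c_1\log2/\log\log D}$.
\end{proof}

\section{Quadratic Forms and Linnik's Basic Lemma}

The next lemma is classical; compare \cite[Prop.~3.4]{ELMV}. We include the proof because we need a divisor function where one usually writes $D^\varepsilon$.

\begin{lemma}\label{l:gauss}
Consider a unimodular symmetric bilinear form on $\Z^3$, and let $q=\smat{N&B\\B&n}$ be integral with $N\ne0$ and $\Delta=\det q\ne0$. The pairs $(u,u')$ with Gram matrix $q$ and $u$ primitive form at most $2\tau(|\Delta|)^2\gcd(N,B)$ orbits under the integral orthogonal group. Those that extend to a basis form at most $2\tau(|\Delta|)$ orbits.
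\end{lemma}

\begin{proof}
Suppose that $(u,u',u'')$ is a basis. Its Gram matrix is $\smat{q&b^T\\b&c}$, and $c\Delta-b\operatorname{adj}(q)b^T$ is the determinant $\pm1$ of the form. So the orbit is determined by the class of $b$ in the group $\Z^2/\Z^2q$ of order $|\Delta|$, and $b\operatorname{adj}(q)b^T\equiv\mp1\pmod\Delta$. A solution $b$ of this congruence generates the group. The other solutions are the $jb$ with $j^2\equiv1\pmod\Delta$, and there are at most $2\tau(|\Delta|)$ of them.

In general the saturation of $\Z u+\Z u'$ has a basis $u,(u'+iu)/j$ with $j^2\mid\Delta$, $0\le i<j$ and $B+iN\equiv0\pmod j$. For each $j$ there are at most $\gcd(N,B)$ such $i$. Apply the first case to this basis.
\end{proof}

In particular $v\mapsto Q_v$ is at most $\cL$-to-one. If $Q_v=\smat{a&b\\b&c}$ and $\|\theta_\infty\|>H$, then $|b|\le a\ll\sqrt D/H^2$ and $a\mid b^2+D$. There are at most $\cL(1+\sqrt D/H^2)$ such forms. By \eqref{e:input} we can therefore fix $H=\exp(O(\lambda))$ such that
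\begin{equation}\label{e:tight}
\Omega^\circ=\{\|\theta_\infty\|\le H\}\quad\text{satisfies}\quad\mu(\Omega^\circ)\ge1-J^{-1}.
\end{equation}

\begin{proposition}\label{p:flat}
Let $L\le D^{1/4}$ be a product of primes in $S$, and let $\cE$ be a subset of $\SL_2(\Z/L)$ of density $\eta$. Then
\[
\mu\bigl(\Omega^\circ\cap\{\theta\bmod L\in\cE\}\bigr)\le\cL\,\eta^{1/2}.
\]
The same holds for $k\bmod L$ and subsets of $\SO_3(\Z/L)$.
\end{proposition}

\begin{proof}
We may assume $L>1$. To $Q_v=\smat{a&b\\b&c}$ attach $u=(a+c,a-c,2b)$. This vector has norm $4D$ for the form $x_1^2-x_2^2-x_3^2$. Its content is at most $2$, because $Q_v$ is a corner of a unimodular matrix. On $\Omega^\circ$ its length is $O(H^2\sqrt D)$.

We count pairs $u\ne\tilde u$ of such vectors with $u\equiv\tilde u\pmod L$. Put $u'=(u-\tilde u)/L$ and $n=\langle u',u'\rangle$. Then $n\ll H^4D/L^2$ and $2\langle u,u'\rangle=Ln$. The Gram matrix of $u,u'$ is non-singular, since the vectors are independent and $u^\perp$ is definite. Hence $n\ne0$. Lemma \ref{l:gauss}, applied to $u$ divided by its content, gives at most $\cL\gcd(4D,n)$ orbits for each $n$. An isometry that maps one of our vectors to another has entries $O(H^\star)$, so each orbit contributes $O(H^\star)$ pairs. Summing over $n$ gives at most $\cL D/L^2$ pairs. The pairs with $u=\tilde u$ obey the same bound.

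So two independent points of $\Omega$ both lie in $\Omega^\circ$ and have congruent forms with probability at most $\cL L^{-2}$. Now $\theta\bmod L$ determines $Q_v\bmod L$, and for given $v$ it is uniform on a set of $\varphi(L)\ge L/\cL$ elements. The probability that the two points lie in $\Omega^\circ$ and share $\theta\bmod L$ is therefore at most $\cL L^{-3}$. Since $|\cE|\le\eta L^3$, the Cauchy--Schwarz inequality finishes the proof. For $\SO_3$ use $u=v$ and the sum of three squares, noting that $v\not\equiv-v\pmod L$.
\end{proof}

\section{Equidistribution on the Semisimple Factors}

\subsection{The spectral gap}
Let $p\in S$, let $j\in\{1,2\}$, and let $\phi,\phi'\in L^2(Y_0)$ be $K_{0,p}$-invariant. The bound $1/4$ towards the Ramanujan conjecture for $\operatorname{GL}_2$ gives (see \cite{COU})
\begin{equation}\label{e:gap}
\Bigl|\int\phi(xt_p^j)\phi'(x)\,dx-\int\phi\int\phi'\Bigr|\ll p^{-1/2}\|\phi\|_2\|\phi'\|_2 .
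\end{equation}
The same holds on $Y_1$ for $K_{1,p}$-invariant functions that are also invariant under $\mathsf T(\Z_s)$ for all $s\in S$. Indeed, the infinite-dimensional automorphic representations of $\SO_3$ are tempered at $p$ by Jacquet--Langlands and Deligne, as in \cite{LPS,EMV}. The one-dimensional ones are quadratic characters of the spinor norm. Those with the stated invariance are unramified at every prime, and hence trivial.

The loss $\cL$ in Proposition \ref{p:flat} is larger than $J$. We compensate for it with high moments.

\begin{lemma}\label{l:moments}
Let $\phi$ be real with $|\phi|\le1$ and $\int\phi=0$. Suppose that $\phi$ is a function on $Y_0$ of level prime to $L_0$, or on $Y_1$ of level $1$. For every even $n$, and $D$ large in terms of $n$, we have $\|\cA\phi\|_n\ll_n(3/4)^r$.
\end{lemma}

\begin{proof}
Let $\phi_0=\phi$ and $\phi_i(x)=\frac12(\phi_{i-1}(x)+\phi_{i-1}(xt_{q_i}))$, so that $\phi_r=\cA\phi$. Then \eqref{e:gap} applies with $p=q_i$ to the powers of $\phi_{i-1}$. The bilinear form in \eqref{e:gap} is trivially bounded on $L^1\times L^\infty$ and $L^\infty\times L^1$. By interpolation, for $0<j<n$,
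\[
\int\phi_{i-1}^j(xt_{q_i})\,\phi_{i-1}^{n-j}(x)\,dx=\int\phi_{i-1}^j\int\phi_{i-1}^{n-j}+O\bigl(q_i^{-1/n}\|\phi_{i-1}\|_n^n\bigr).
\]
The main term vanishes for $j=1$ and $j=n-1$. Otherwise it is at most $\|\phi_{i-1}\|_{n-2}^n$. The binomial theorem gives
\[
\|\phi_i\|_n^n\le\bigl(2^{1-n}+O(q_i^{-1/n})\bigr)\|\phi_{i-1}\|_n^n+\|\phi_{i-1}\|_{n-2}^n,
\]
without the last term if $n=2$. Since $2^{1-n}<(3/4)^n$, induction on $n$ shows $\|\phi_i\|_n\ll_n(3/4)^i$.
\end{proof}

\subsection{Generic points}
\begin{proposition}\label{p:single}
Let $|\phi|\le1$. Suppose that $\phi$ has complexity at most $J$ on $Y_0$, or has level $1$ and norm at most $J$ on $Y_1$. Then $|\cA\phi-\int\phi|\le J^{-1/4}$ outside a set of $\mu$-measure $O(J^{-1})$.
\end{proposition}

\begin{proof}
We treat $Y_0$; the case of $Y_1$ is the same. By Lemma \ref{l:moments}, the set where $|\cA\phi-\int\phi|>\frac12J^{-1/4}$ has Haar measure $O_n(J^{-n/7})$. Let $L\le JL_0$ be a level of $\cA\phi$. Cover $\{\|\theta_\infty\|\le H\}$ by $\cL$ balls $U$ of radius $J^{-2}$. Let $\cE_U$ be the set of classes in $\SL_2(\Z/L)$ for which the inequality of the proposition fails at some point of $U$. All of $U\times\cE_U$ then maps into the set above, and the map is at most $\cL$-to-one. So $\cE_U$ has density $O_n(\cL J^{-n/7})$. By Proposition \ref{p:flat} and \eqref{e:tight}, the exceptional set has measure $O_n(\cL J^{-n/14})+J^{-1}$. Choose $n$ large in terms of $\sigma_0$.
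\end{proof}

Let $Z_0=J^{\delta_0}$, where $\delta_0>0$ is a small absolute constant. A point $x\in Y_0$ is \emph{generic} if
\[
\Bigl|\cA\phi(x)-\int\phi\Bigr|\le Z_0^{-1}\quad\text{for all $\phi$ of complexity at most $Z_0$.}
\]
The set of generic points is invariant under $K_{0,p}$ for $p\nmid L_0$.

\begin{corollary}\label{c:generic}
The points that are not generic have $\mu$-measure at most $Z_0^{-1}$.
\end{corollary}

\begin{proof}
For each level $M\le Z_0$ prime to $L_0$, choose $Z_0^\star$ non-negative functions $\psi_i$ on $Y_0/K_0(M)$ of norm $Z_0^\star$, with supports of diameter at most $Z_0^{-3}$. We can arrange that $\sum\psi_i\le1$, with equality where $\hgt\le Z_0^2$. A function $\phi$ of level $M$ and norm at most $Z_0$ differs from a combination $\sum\phi(x_i)\psi_i$ by at most $Z_0^{-2}+Z_0(1-\sum\psi_i)$. So if $x$ satisfies the inequality of Proposition \ref{p:single} for all $\psi_i$, then $\cA\phi(x)-\int\phi\ll Z_0^\star J^{-1/4}+Z_0^{-2}$. This fails on a set of measure $O(Z_0^\star/J)$.
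\end{proof}

\section{The Sieve}\label{s:sieve}

Let $M\le J$ be a level prime to $L_0$, and put $L=ML_0\le D^{\delta/900}$. Let $\mathcal B$ be the product of $K(L)$ and the ball of radius $1/J$ around the identity in $\G(\R)$. We partition $\Omega^\circ$ into measurable \emph{cells} such that $\tilde x_1^{-1}\tilde x_2\in\mathcal B$ for any two points of a cell. This can be done with at most $\cL L^{15}\le\cL D^{\delta/60}$ cells.

The \emph{digit} of a point of $\Omega$ at $p\in S$ is the coset
\[
\dig_p=\theta_pt_pK_{0,p}.
\]
It depends only on $\theta_p\bmod p^2$, and takes each of its $p(p+1)$ values equally often on $\SL_2(\Z/p^2)$.

Let $p\nmid L$, and let $x^*$ and $x$ be points of one cell, with $\tilde x=\tilde x^*b$. For $\phi$ of level $M$ on $Y$ we have
\begin{equation}\label{e:cell}
|\cA\phi(xt_p)-\cA\phi(x^*b_pt_p)|\le\|\phi\|/J .
\end{equation}
For fixed $x^*$, the digit of $x$ and the image of $b_pt_p$ in $\SL_2(\Q_p)/K_{0,p}$ determine each other.

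\begin{proposition}\label{p:sieve}
Let $P=J^\varepsilon$ with $0<\varepsilon\le\frac12$ fixed. For $p\in\cP(P)$ let $E_p\subset\Omega$ be measurable. Suppose that for every cell $\cC$, the digit at $p$ takes at most $p^{1-\delta}(p+1)$ values on $E_p\cap\cC$. Then $\E_{p\in\cP(P)}\,\mu(E_p)\ll P^{-\delta/4}$.
\end{proposition}

\begin{proof}
Let $N=\lfloor\log D/(8\log2P)\rfloor$. Then $N\ll\log\log D$ and $P^N\ge D^{1/9}$. For distinct $p_1,\dots,p_N\in\cP(P)$, Proposition \ref{p:flat} with modulus $(p_1\cdots p_N)^2\le D^{1/4}$ gives
\[
\mu(\cC\cap E_{p_1}\cap\dots\cap E_{p_N})\le\cL P^{-\delta N/2}.
\]
Let $E$ be the set of points of $\Omega^\circ$ that lie in $E_p$ for a proportion at least $P^{-\delta/4}$ of the primes. By \eqref{e:input}, such a point lies in $E_{p_1}\cap\dots\cap E_{p_N}$ for a proportion at least $(P^{-\delta/4}/2)^N$ of the $N$-element subsets of $\cP(P)$. Averaging over the subsets and summing over the cells, we get
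\[
\mu(E)\le\cL D^{\delta/60}2^NP^{-\delta N/4}\le D^{-\delta/100}.
\]
Together with \eqref{e:tight} this proves the claim.
\end{proof}

\section{Averages over Hecke Neighbours}

This section concerns $Y_2$ alone and does not involve $\mu$.

\subsection{Fourier expansion}
Write $[\theta,\xi]$ for the class of $(\theta,\xi\theta)$ in $Y_2$. Let $\psi$ be the character of $\Q_S/\Z^S$ that equals $e(\cdot)$ on $\R$ and is trivial on each $\Z_s$. A function $G$ on $Y_2$ has an expansion
\[
G[\theta,\xi]=\sum_w\hat G(\theta,w)\psi(\xi w)
\]
over columns $w\in(\Z^S)^2$. We have $\hat G(\gamma\theta,\gamma w)=\hat G(\theta,w)$ for $\gamma\in\SL_2(\Z^S)$. As a function of $\theta$, the coefficient $\hat G(\theta,w)$ has norm $O(\|G\|)$. If $G$ has level $M$, it is right $K_0(M)$-invariant and vanishes unless $\theta_s^{-1}w\in M^{-1}\Z_s^2$ for all $s\in S$.

We call $G$ \emph{$Z$-oscillating} if it has complexity at most $Z$ and $\hat G(\theta,w)=0$ unless $0<|\theta_\infty^{-1}w|\le Z$.

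\begin{lemma}\label{l:decomp}
If $G$ has complexity at most $Z^{1/3}$ and $Z$ is large, then $G=G_0+G_1+O(\|G\|/Z)$. Here $G_0$ is a function on $Y_0$ with $\int G_0=\int G$, the function $G_1$ is $Z$-oscillating, and both have the level of $G$ and norm $O(\|G\|)$.
\end{lemma}

\begin{proof}
Take $G_0=\hat G(\cdot,0)$. To obtain $G_1$, convolve $G-G_0$ on the right, along the translations $\R^2$, with $Z^2\rho(Z\,\cdot)$. Here $\rho$ is a fixed Schwartz function of integral $1$ whose Fourier transform is supported in the unit disc.
\end{proof}

\subsection{Neighbours as lines}
Fix a $Z$-oscillating $G$ of level $M\le Z$ and a prime $p\in S$ with $Z\le p^{1/10}$. Put
\[
\cH=p^{-1}\Z_p\times\Z_p,\qquad\varpi=\diag(1,p^{-1}),
\]
and identify $\cH/p\cH$ with $\F_p^2$ by $z\mapsto pz\varpi$. The preimage of an affine line $\ell\subset\F_p^2$ has the form $\cD_\ell=z+\Z_p^2\sigma_\ell^{-1}$, where $\sigma_\ell\in\SL_2(\Q_p)$ depends only on the direction of $\ell$. The element $h_\ell=(1,-z)(\sigma_\ell,0)$ maps $\cD_\ell$ onto $\Z_p^2$, and this property determines $h_\ell K_{2,p}$. For example, $t_p$ belongs to the line $z_2=0$, and the identity belongs to the vertical line $z_1=0$.

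Let $\omega$ be a function on lines with $|\omega|\le1$, supported on at most one line in each direction. Put
\[
T_\omega(x)=\frac1p\sum_\ell\omega(\ell)G(xh_\ell),\qquad\Phi_\omega(\theta)=\sup_\xi|T_\omega[\theta,\xi]| .
\]
Then $\Phi_\omega$ is a function on $Y_0$ of level $Mp^2$ and norm $O(Z)$.

By strong approximation, every point of $Y_0$ has a representative with
\[
\theta_\infty=\sqrt p\,\varpi\theta',\qquad\theta_p=\varpi g\varpi^{-1},\qquad g\in\SL_2(\Z_p),\qquad\theta_s\in\SL_2(\Z_s)\ \ (s\ne p).
\]
Let $\hgt_p$ be the least possible $\|\theta'\|$. The set $\{\hgt_p>W\}$ has measure $O(W^{-2})$. Haar measure on $Y_0$ is obtained by letting $\theta'$ run over a fundamental domain for $\SL_2(\Z)$, with $g$ and the $\theta_s$ independent and uniform.

Suppose that $\|\theta'\|\le W$, where $W\ge Z$ and $X=W^3\sqrt p<p$. We have $[\theta,\xi]h_\ell=[\theta\sigma_\ell,\xi-z\theta_p^{-1}]$. The frequencies that occur at this point are of the form $w=\varpi n/M$ with $n\in\Z^2$ and $0<|n|\le X$. Since $z\theta_p^{-1}w=(pz\varpi)g^{-1}n/(Mp)$, the frequency $w$ occurs only if $g^{-1}n\bmod p$ is orthogonal to the direction of $\ell$. In that case
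\begin{equation}\label{e:lattice}
\theta_p\sigma_\ell\Z_p^2=\Z_pw+p\varpi\Z_p^2
\end{equation}
as lattices of columns, so that $a(n)=\hat G(\theta\sigma_\ell,w)$ does not depend on $g$. It follows that
\begin{equation}\label{e:T}
T_\omega[\theta,\xi]=\frac1p\sum_{0<|n|\le X}a(n)\,\Psi(g^{-1}n/M)\,e(\alpha n),\qquad|a(n)|\le Z .
\end{equation}
Here $\alpha\in\R^2$ is defined by $e(\alpha n)=\psi(\xi\varpi n/M)$. The function $\Psi$ on $\F_p^2$ is given by $\Psi(n)=\omega(\ell)e(\varphi(n)/p)$ if $n\ne0$ and the support of $\omega$ contains a line $\ell=\{z:zn=\varphi(n)\}$, and by $\Psi(n)=0$ otherwise. Note that $\varphi$ is homogeneous of degree one.

\subsection{Lines in general position}
Let $p^{-1/2}\le\nu\le1$. We consider two cases.
\begin{enumerate}
\item[(i)] The lines in the support of $\omega$ are not vertical, and no point lies on more than $\nu p$ of them.
\item[(ii)] The lines in the support of $\omega$ pass through one point, and $\sum_\ell\omega(\ell)=0$.
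\end{enumerate}
For a quadruple $\mathbf n$ in $\F_p^2$ with $n_1+n_2=n_3+n_4$ put
\[
\Xi(\mathbf n)=\E_{g\in\SL_2(\F_p)}\Psi(gn_1)\Psi(gn_2)\overline{\Psi(gn_3)\Psi(gn_4)} .
\]

\begin{lemma}\label{l:finite}
In both cases $\E_{\mathbf n}|\Xi(\mathbf n)|\ll\nu^{1/2}$.
\end{lemma}

\begin{proof}
(i) Apart from a proportion $O(1/p)$ of the quadruples, $n_1,n_2,n_3$ are pairwise independent. Write $n_3=n_1'+n_2'$ with $n_i'$ a multiple of $n_i$. These quadruples are partitioned into the families
\[
(n_1+jn_1',\ n_2+jn_2',\ n_3+jn_3,\ n_4),
\]
where $j\in\F_p$ avoids the at most three values that make one of the first three entries vanish. Along a family we have $\Xi=\E_g\Theta(g)e(j\Sigma(g)/p)$, where
\[
\Sigma(g)=\varphi(gn_1')+\varphi(gn_2')-\varphi(gn_3).
\]
Here $|\Theta|\le1$, and $\Theta(g)=0$ unless the support of $\omega$ contains lines $\ell_1,\ell_2,\ell_3$ with normals $gn_1,gn_2,gn_3$. By Parseval, the mean of $|\Xi|^2$ over the family is bounded by a constant times the largest probability of an event $\{\Theta\ne0,\ \Sigma=\varsigma\}$. The three lines determine $g$ up to sign. So it suffices to show that at most $O(\nu p^3)$ triples of lines occur for each $\varsigma$.

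If $\varsigma=0$, the lines are concurrent, and there are at most $\nu p^3$ such triples. Let $\varsigma\ne0$, and write $\ell_i$ as $z_2=u_iz_1+\beta_i$. The vectors $gn_1',gn_2',-gn_3$ sum to zero. They are therefore the normals $(-u_i,1)^T$ multiplied by $\zeta(u_2-u_3)$, $\zeta(u_3-u_1)$, $\zeta(u_1-u_2)$ for some $\zeta$. Computing $\Sigma$ and $\det(n_1',n_2')$ and eliminating $\zeta$, we find
\[
\bigl(\beta_1(u_2-u_3)+\beta_2(u_3-u_1)+\beta_3(u_1-u_2)\bigr)^2=-\frac{\varsigma^2}{\det(n_1',n_2')}(u_1-u_2)(u_2-u_3)(u_3-u_1).
\]
Fix $\ell_1$. For each $\ell_2$ this confines $(u_3,\beta_3)$ to an absolutely irreducible conic, whose vertical tangents are at $u_1$ and $u_2$. Different $\ell_2$ have different slopes, so they give different conics, which share at most four points. By the Cauchy--Schwarz inequality there are $O(p^{3/2})$ pairs $(\ell_2,\ell_3)$. This gives $O(p^{5/2})=O(\nu p^3)$ triples.

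(ii) Now $\varphi$ is linear and the exponentials cancel, so we may regard $\Psi=\omega$ as a function on directions. Suppose that $n_1+n_2$ and $n_3$ are independent, and replace $n_3$ by $jn_3$ with $j\in\F_p^\times$. The first three factors in $\Xi$ do not change, while $n_4$ runs through distinct directions. The group acts doubly transitively on directions and $\sum\omega=0$. Hence the functions $g\mapsto\omega(gn)$ for distinct directions $n$ have inner products of size at most $1/p$. Their Gram matrix has norm at most $2$, so $\sum_j|\Xi|^2\le2$.
\end{proof}

\begin{proposition}\label{p:uniform}
In both cases $\int\Phi_\omega\ll Z^7\nu^{1/100}$.
\end{proposition}

\begin{proof}
Take $W=Z\nu^{-1/200}$, so that $X<p$. The set $\{\hgt_p>W\}$ contributes $O(ZW^{-2})$. Elsewhere we use \eqref{e:T} and fix everything except $g$. The square of the sum in \eqref{e:T} has $O(X^2)$ frequencies, so
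\[
\E_g(p\Phi_\omega)^4\ll X^2\,\E_g\int_{\R^2/\Z^2}|pT_\omega|^4\,d\alpha\le X^2Z^4\sum_{\mathbf n}|\Xi(\mathbf n/M)| .
\]
The last sum is over integer quadruples with $n_1+n_2=n_3+n_4$ and $|n_i|\le X$. We claim that it is $O(X^6\nu^{1/6})$. This gives $\E_g\Phi_\omega\ll ZW^6\nu^{1/24}\le Z^7\nu^{1/100}$, as required.

Let $\mathbf a,\mathbf b\in\Z^3$ be the rows of the matrix $(n_1,n_2,n_3)$, and let $\mathbf d=\mathbf a\times\mathbf b$. There are $O(X^4)$ triples with $\mathbf d=0$. Otherwise let $\mathbf d_0$ be the primitive vector in the direction of $\mathbf d$. The lattice $\mathbf d_0^\perp$ has covolume $|\mathbf d_0|$ and contains two independent vectors of length at most $2X$. So it has $O(X^2/|\mathbf d_0|)$ points of that length. Put $U=\nu^{-1/6}$. The triples with $|\mathbf d_0|\le X^2/U$ number
\[
O\Bigl(\sum_{|\mathbf d_0|\le X^2/U}X^4|\mathbf d_0|^{-2}\Bigr)=O(X^6/U).
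\]
Among the other triples, each $\mathbf d$ occurs $O(U^2)$ times, and each class modulo $p$ contains $O(X^6/p^3)$ values of $\mathbf d$. The non-zero classes parametrize the $\SL_2(\F_p)$-orbits of triples spanning $\F_p^2$. These orbits have equal size, and $\Xi$ is constant on each. By Lemma \ref{l:finite} the sum is $O(X^6(U^{-1}+U^2\nu^{1/2}))$, which proves the claim.
\end{proof}

\subsection{The full pencil}
Call $y\in\Q_S^2$ \emph{$W$-short} if $|y_\infty|\le W$ and $y_s\in\Z_s^2$ for all $s\in S$.

\begin{proposition}\label{p:pencil}
There is an absolute constant $C_0$ with the following property. Let $\omega$ be the indicator function of the $p+1$ lines through $0$, and let $W\ge\max(Z,2)$ with $W^{C_0}\le p$. If $\hgt_p(x)\le W$ and $|T_\omega(x)|\ge1/W$, then for some $1\le m\le W^{C_0}$ the set $V_m(x)$ contains a $W^{C_0}$-short vector $y$ with $y_p\in p\cH$.
\end{proposition}

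\begin{proof}
The exponents $\star$ below do not depend on $C_0$, which is chosen last. In \eqref{e:T} we now have $\Psi=1$ away from $0$. Write $n=k\gamma e_1$ with $k\ge1$, $\gamma\in\SL_2(\Z)$ and $e_1=(1,0)^T$. The terms with $k>U$ contribute $O(ZX^2/(pU))$, so we may restrict to $k\le W^\star$.

Let $\mathsf u(\tau)=\smat{1&\tau\\0&1}$. Each primitive vector is the first column of exactly $M$ classes in $\SL_2(\Z)/\langle\mathsf u(M)\rangle$. We sort these classes by their cosets $\gamma_0\Gamma(M)$, where $\Gamma(M)$ is the principal congruence subgroup and $\|\gamma_0\|\le W^\star$. For some $k$ and $\gamma_0$ we get
\[
\Bigl|\sum_{\gamma_1\in\Gamma(M)/\langle\mathsf u(M)\rangle}a(k\gamma_0\gamma_1e_1)\,e(k\alpha\gamma_0\gamma_1e_1)\Bigr|\ge pW^{-\star}.
\]

Put $\gamma'=\varpi\gamma_0\gamma_1\varpi^{-1}\in\SL_2(\Z[1/p])$. Then $w=\frac kM\gamma'e_1$, and the lattice \eqref{e:lattice} is $\gamma'\Z_p^2$. So the finite part of $\gamma'^{-1}\theta\sigma_\ell$ lies in $K_0$, and modulo $K_0(M)$ it does not depend on $\gamma_1$. The coefficient $a(n)=\hat G(\gamma'^{-1}\theta\sigma_\ell,\frac kMe_1)$ therefore equals $f(\gamma'^{-1}\theta_\infty)$ for a fixed function $f$ on $\SL_2(\R)$. This function has norm $O(Z)$, is left $\mathsf u(M)$-invariant, and vanishes at $b$ unless $|b^{-1}e_1|\le ZM$.

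Write $\gamma_1=\smat{a&*\\c&\bar a}$, so that $a\bar a\equiv1\pmod{cM}$. For $c\ne0$ we have
\[
\gamma'^{-1}\theta_\infty=\Bigl(\begin{pmatrix}A&-1/C\\C&0\end{pmatrix}\mathsf u(\tau)\Bigr)^{-1}\gamma_0^{-1}\theta',\qquad A=\frac a{\sqrt p},\quad C=\frac c{\sqrt p},\quad\tau=\frac{p\bar a}c .
\]
Thus the coefficient is a function of $(A,C,\tau)$ that is $M$-periodic in $\tau$ and supported in $|A|,|C|\le W^\star$. We cut off the range $|C|\le W^{-\star}$ smoothly, at negligible cost. What remains has Lipschitz constant at most $W^\star$. On a box containing its support we approximate it, to any required accuracy $W^{-\star}$, by a trigonometric polynomial with frequencies and coefficients at most $W^\star$. Hence there are an integer $|h|\le W^\star$, a vector $\alpha'=k\alpha\gamma_0+O(W^\star/\sqrt p)$ and $X'\le W^\star\sqrt p$ such that
\begin{equation}\label{e:kl}
\Bigl|\sum_{a,c}e\Bigl(\alpha_1'a+\alpha_2'c+\frac{hp\bar a}{cM}\Bigr)\Bigr|\ge pW^{-\star}.
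\end{equation}
The sum is over coprime $(a,c)\equiv(1,0)\pmod M$ with $|a|,|c|\le X'$ and $c\ne0$.

Suppose that $h\ne0$. For each $c$, detect $a\equiv1\pmod M$ by additive characters and complete the sum over $a$ modulo $cM$. Since $p\nmid cM$, Weil's bound for Kloosterman sums \cite[Cor.~11.12]{IK} shows that the sum over $a$ is $O(W^\star p^{1/100}(1+\sqrt p/|c|)|c|^{1/2})$. The left side of \eqref{e:kl} is then $O(W^\star p^{4/5})$, a contradiction for large $C_0$.

So $h=0$. We restore the terms with $c=0$ and remove the coprimality by M\"obius inversion. As before, only common divisors $j\le W^\star$ matter. For each $j$ the sum runs over a coset of $jM\Z^2$ and is a product of two geometric series. Hence $jM\alpha'$ is within $W^\star/\sqrt p$ of $\Z^2$ for some $j\le W^\star$. With $m=jk$ it follows that $mM\alpha\in\beta+\Z^2$ for some $|\beta|\le W^\star/\sqrt p$.

This means that $\psi(m\xi\varpi n)=e(\beta n)$ for all $n\in\Z^2$. The annihilator of $\varpi\Z^2$ in $\Q_S^2$ is $(\Z^S)^2+\prod_s\Z_s^2\varpi^{-1}$. So there is $\xi_0\in(\Z^S)^2$ such that $m\xi+\xi_0$ has real part $\beta\varpi^{-1}$ and finite parts in $\Z_s^2\varpi^{-1}$. The vector $y=(m\xi+\xi_0)\theta$ lies in $V_m(x)$. It has $y_\infty=\sqrt p\,\beta\theta'$, it is integral at $s\ne p$, and $y_p\in\Z_p^2\varpi^{-1}=p\cH$.
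\end{proof}

\section{Equidistribution of the Grids}\label{s:grids}

In this section $P=Z_0^{1/3}$, and $\E_p$ is the average over $\cP(P)$.

\subsection{Staying away from the torsion sections}
Let $\cN_p(W)$ be the set of $x\in Y_2$ with the following property. For some $1\le m\le W$ there are at least $J/W$ elements $t\in\cM$ and $W$-short vectors $y^t\in V_m(xt)$ such that the first coordinates $y^t_{p,1}$ are all congruent modulo $p$.

\begin{lemma}\label{l:torsion}
If $W\le P$ is large, then $\E_p\,\mu(\cN_p(W))\ll W^\star P^{-1/3}$.
\end{lemma}

\begin{proof}
For $t'=t^{-1}t''$ with $t,t''\in\cM$, let $\mathcal R(t')$ be the set of $x$ such that some $V_m(x)$ with $1\le m\le W$ contains a $W$-short $y$ for which $yt'$ is also $W$-short. We first bound its measure. Let $c$ be the product of the $q_i$ that occur in $t'$. The vector $y$ corresponds to $u\in\Z^3$ with $u\cdot v=m$. At each $q_i\mid c$, one coordinate of $y$ is divisible by $q_i$. By \eqref{e:norm}, we get $|u|^2\ll W^2\sqrt D$ and $D|u|^2\equiv m^2\pmod c$. For each $m$ this leaves $O(W^2\sqrt D/c)$ values of $|u|^2$. Each value gives at most $\cL$ pairs $(v,u)$ by Lemma \ref{l:gauss}. So $\mu(\mathcal R(t'))\le\cL/c$.

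If at least $r/4$ primes occur in $t'$, then $c\ge D^{c_1}$. By Hoeffding's inequality this holds for all but a proportion $e^{-r/8}\le J^{-1/6}$ of the pairs $(t,t'')$. Therefore
\begin{equation}\label{e:R}
\E_{t,t''\in\cM}\,\mu(\mathcal R(t^{-1}t''))\ll J^{-1/6}.
\end{equation}

Now let $x$ be a generic point in the support of $\mu$. Then $\hgt(xt)\le W$ for all but $J/(2W)$ elements $t\in\cM$, and for such $t$ each $V_m(xt)$ has $O(W^4)$ elements that are $W$-short. Consider the tuples $(m,t,t'',y,y'')$ where $1\le m\le W$, both $xt$ and $xt''$ have height at most $W$, and $y\in V_m(xt)$ and $y''\in V_m(xt'')$ are $W$-short. There are at most $W^\star$ tuples for each pair $(t,t'')$. If $x\in\cN_p(W)$, then at least $J^2/(4W^2)$ tuples satisfy $y_{p,1}\equiv y''_{p,1}\pmod p$.

The vectors $yt^{-1}$ and $y''t''^{-1}$ of $V_m(x)$ correspond to $u,u''\in(q_1\cdots q_r)^{-1}\Z^3$. If $u=u''$, then $xt\in\mathcal R(t^{-1}t'')$. If $u\ne u''$, then $L_0|u-u''|^2$ is a positive integer less than $D$. By \eqref{e:norm} the congruence forces $p$ to divide this integer, which is possible for at most $\log D$ primes $p\in\cP(P)$. Hence
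\[
\E_p\,\mathbf 1_{\cN_p(W)}(x)\le W^\star\Bigl(\frac{\log D}{|\cP(P)|}+\E_{t,t''}\mathbf 1_{\mathcal R(t^{-1}t'')}(xt)\Bigr).
\]
Integrate, and use the invariance of $\mu$, \eqref{e:input}, \eqref{e:R} and Corollary \ref{c:generic}.
\end{proof}

\subsection{Generic grids}
\begin{proposition}\label{p:grids}
Let $Z_1=P^{\delta/30}$. If $G$ has complexity at most $Z_1$ on $Y_2$, then $|\cA G-\int G|\le Z_1^{-1}$ outside a set of $\mu$-measure at most $Z_1^{-1}$.
\end{proposition}

\begin{proof}
Put $Z=Z_1^3=P^{\delta/10}$. By Lemma \ref{l:decomp} and Corollary \ref{c:generic}, it suffices to show for a $Z$-oscillating $G$ of level $M\le Z$ that the set $E=\{|\cA G|\ge1/Z\}$ has measure $O(P^{-\delta/4})$.

Let $W=P^{300\delta}$ and $W_1=W^{C_0+1}$. We now fix $\delta\le10^{-5}$ so small that $W_1\le P$ and that Lemma \ref{l:torsion} gives $\E_p\,\mu(\cN_p(W_1))\ll P^{-1/4}$. Define
\[
E_p=\{x\text{ generic}:xt_p\in E\setminus\cN_p(W_1)\}.
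\]
By invariance, $\mu(E)\le\E_p\,\mu(E_p)+O(P^{-1/4})$. So we only need to verify the hypothesis of Proposition \ref{p:sieve}.

Suppose that it fails for a prime $p$ and a cell $\cC$, and fix $x^*\in E_p\cap\cC$. For $x\in\cC$ write $\tilde x=\tilde x^*b$, and retain only the $\G_2$-part of $b$. The lattice $\cH$ has $p+1$ images under $\SL_2(\Z_p)$. So $k^{-1}b_p$ preserves $\cH$ for one of $p+1$ fixed elements $k\in\SL_2(\Z_p)$. Then $k^{-1}b_pt_p\in h_\ell K_{2,p}$ for a line $\ell$. This line is not vertical, because $k^{-1}b_p$ preserves $\Z_p^2$ and hence the vertical direction. The digit of $x$ is determined by $k$ and the direction of $\ell$.

Consequently, for some $k$, the points of $E_p\cap\cC$ yield more than $p^{1-\delta}$ lines with distinct directions. Choose one line in each of these directions. The point $x'=x^*k$ is generic. By \eqref{e:cell} there are numbers $\omega(\ell)$ of modulus one such that
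\begin{equation}\label{e:list}
\omega(\ell)\,\cA G(x'h_\ell)\ge1/(2Z)
\end{equation}
for each chosen line. We put $\omega=0$ on all other lines, and let $\nu=p^{-200\delta}$.

\emph{Case 1: no point lies on more than $\nu p$ chosen lines.} The function $\Phi_\omega$ has complexity at most $Z_0$. By \eqref{e:list}, genericity and Proposition \ref{p:uniform},
\[
\frac{p^{-\delta}}{2Z}\le\cA T_\omega(x')\le\cA\Phi_\omega(x')\le\int\Phi_\omega+Z_0^{-1}\ll Z^7p^{-2\delta}.
\]
This is impossible, since $Z^8\le p^{4\delta/5}$.

\emph{Case 2: the class of some $z_0\in\cH$ lies on more than $\nu p$ chosen lines.} Discard the other lines, so that $\cA T_\omega(x')\ge\nu/(2Z)$. Let $\omega_1$ be the indicator function of all lines through $z_0$. Write $\omega=\bar\omega\omega_1+2\omega_0$, where $\bar\omega$ is the mean of $\omega$ on these lines. Then $\omega_0$ satisfies (ii), and as before $\cA\Phi_{\omega_0}(x')\ll Z^7p^{-1/200}=o(\nu/Z)$. Hence $\cA|T_{\omega_1}|(x')\ge\nu/(4Z)$.

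Since $|T_{\omega_1}|\le2Z$, we have $|T_{\omega_1}(x't)|\ge1/W$ for at least $2J/W$ elements $t\in\cM$. By genericity, only $O(J/W^2)$ of them have $\hgt_p(x't)>W$. For the others we apply Proposition \ref{p:pencil} to $x''t$, where $x''=x'(1,-z_0)$. For one value $m\le W^{C_0}$ and at least $J/W_1$ elements $t$, we obtain $W^{C_0}$-short vectors $y^t\in V_m(x''t)$ with $y_p^t\in p\cH$.

Take a point $x\in E_p\cap\cC$ whose line passes through $z_0$. Write $k^{-1}b_pt_p=(1,-z_0)(\sigma,z)$. Then $z\in\Z_p^2$, because $z$ is the image of $z_0\in\cD_\ell$. Moreover $p\cH\sigma=p\cH t_p=p\Z_p\times\Z_p$. We have
\[
xt_pt=x''t\,(\sigma,z)\,t^{-1}b't,
\]
where $b'$ is $b$ with its component at $p$ removed. The element $t^{-1}b't$ is integral at the finite places and within $1/J$ of the identity at the real place. So $y^t$ is carried to a $W_1$-short vector in $V_m(xt_pt)$, whose component at $p$ is $y_p^t\sigma+mz$. Its first coordinate is congruent to $mz_1$ for every $t$. Thus $xt_p\in\cN_p(W_1)$, contrary to $x\in E_p$.
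\end{proof}

\section{The Joint Equidistribution}

We now change parameters, and put $P=Z_1^{1/10}$ and $Z=P^{\delta/20}$. Let $F_1$ on $Y_1$ and $F_2$ on $Y_2$ have level $1$ and norm at most $Z$. Assume that $F_2$ is either a function on $Y_0$ with integral zero, or $Z$-oscillating. Let $F(x)=F_1(x_1)F_2(x_2)$.

\subsection{Distinct neighbours are almost orthogonal}
\begin{lemma}\label{l:orth}
Let $p\in\cP(P)$. Suppose that the linear parts $\sigma,\sigma'$ of $h,h'\in K_{2,p}t_pK_{2,p}$ satisfy $\sigma K_{0,p}\ne\sigma'K_{0,p}$. Then $\int F_2(xh)\overline{F_2(xh')}\,dx\ll Z^2p^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\sigma^{-1}\sigma'\in K_{0,p}t_p^jK_{0,p}$ with $j\in\{1,2\}$. So for a function on $Y_0$ this is \eqref{e:gap}. For oscillating $F_2$, Parseval's identity in $\xi$ bounds the integral by
\[
\int_{Y_0}\sum_w|\hat F_2(\theta,w)|\,|\hat F_2(\theta\sigma^{-1}\sigma',w)|\,d\theta .
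\]
A term vanishes unless $\theta_p^{-1}w$ lies in the proper sublattice $\Z_p^2\cap\sigma^{-1}\sigma'\Z_p^2$ of $\Z_p^2$. By the Cauchy--Schwarz inequality, it suffices to show that these frequencies contribute $O(Z^2/p)$ to $\int\sum_w|\hat F_2(\theta,w)|^2d\theta$.

Replace $\theta$ by $\theta k$ with $k$ uniform in $K_{0,p}$. If $\theta_p^{-1}w\notin p\Z_p^2$, the condition holds with probability at most $1/(p+1)$. Frequencies with $\theta_p^{-1}w\in p\Z_p^2$ occur only where $\hgt(\theta)\ge p/Z$, which is a set of measure $O(Z^2/p^2)$.
\end{proof}

\begin{proposition}\label{p:joint}
We have $\mu(F)\ll1/Z$.
\end{proposition}

\begin{proof}
For each $p\in\cP(P)$, Lemma \ref{l:orth} concerns $O(p^6)$ functions $G(x)=F_2(xh)\overline{F_2(xh')}$. Each has level $p^2$ and norm at most $2Z^2$. Let $\mathcal G_p$ be the set where $|\cA G|\le p^{-1/3}$ for all of them. By the lemma and Proposition \ref{p:grids}, its complement has measure $O(P^{-4})$. Put
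\[
E=\{|\cA F|\ge1/Z\},\qquad E_p=\{x\in\mathcal G_p:xt_p\in E\}.
\]

Take the cells with $M=1$, and let $x^*\in E_p\cap\cC$. Sort the points of $E_p\cap\cC$ by the $\G_1$-part of the coset $b_pt_pK_p$. There are $p+1$ classes. Suppose that the class of $h_0\in\G_1(\Q_p)$ contains $n$ points with distinct digits, and let $h_1,\dots,h_n$ be the $\G_2$-parts of their elements $b_pt_p$. By \eqref{e:cell} there are numbers $\omega_i$ of modulus one with
\[
\frac n{2Z}\le\E_{t\in\cM}\,F_1(x_1^*th_0)\sum_{i=1}^n\omega_iF_2(x_2^*th_i)\le Z\bigl(nZ^2+n^2p^{-1/3}\bigr)^{1/2}.
\]
The second step uses the Cauchy--Schwarz inequality and $x^*\in\mathcal G_p$. It follows that $n\le8Z^6$.

So the digit takes at most $8Z^6(p+1)\le p^{1-\delta}(p+1)$ values on $E_p\cap\cC$. By invariance and Proposition \ref{p:sieve}, we get $\mu(E)\le\E_p\,\mu(E_p)+O(P^{-4})\ll P^{-\delta/4}$. Therefore
\[
|\mu(F)|=|\mu(\cA F)|\le Z^{-1}+Z^2\mu(E)\ll Z^{-1}.\qedhere
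\]
\end{proof}

\subsection{Proof of Theorem \ref{t:dyn}}
Let $f$ have level $1$ with $\|f\|\le1$, and put $\eta=Z^{-1/5}$. Choose a partition of unity $(\psi_i)$ on $\SO_3(\Z)\backslash\SO_3(\R)$ with $O(\eta^{-3})$ members of norm $O(\eta^{-1})$, where $\psi_i$ is supported within distance $\eta$ of a point $x^{(i)}$. Then
\[
f(x_1,x_2)=\sum_i\psi_i(x_1)f(x^{(i)},x_2)+O(\eta).
\]
By Lemma \ref{l:decomp}, each $f(x^{(i)},\cdot)$ is, up to $O(1/Z)$, the sum of a constant, a function on $Y_0$ with integral zero, and a $Z$-oscillating function. For the constants, Proposition \ref{p:single} and invariance give $\mu(\psi_i)=\int\psi_i+O(J^{-1/4})$. The other two kinds of terms have Haar integral zero, and their $\mu$-integrals are $O(1/Z)$ by Proposition \ref{p:joint}. Hence
\[
\mu(f)-\int f\ll\eta+\eta^{-3}Z^{-1}\ll\eta .
\]
Since $\eta=J^{-c}$ for an absolute $c>0$, the theorem follows.\qed

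\end{document}
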